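# Finite Covers and Local Systems on the Moduli Space of Smooth Hypersurfaces

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Denote by $U=U_{n,d}$ the space of complex forms of degree $d$ in $n+2$ variables with non-zero discriminant. The *moduli stack of smooth hypersurfaces* is $\mathscr H_{n,d}=[U/\mathrm{GL}_{n+2}]$. Its fundamental group
$$\Phi:=\pi_1(\mathscr H_{n,d})$$
is the quotient of $\pi_1(U)$ by a central copy of $\mathbb Z$. A form $F\in U$ defines a hypersurface $M=\{F=0\}$ and a cyclic cover $\widehat M=\{y^d=F\}$ of $\mathbb P^{n+1}$. Their primitive cohomology gives a monodromy representation
$$\rho:\Phi\to \mathrm{GL}(\mathbb H),\qquad \mathbb H=H^n_o(M;\mathbb Q)\oplus H^{n+1}_o(\widehat M;\mathbb Q).$$
The automorphisms of $\mathbb H$ that preserve the cup products and commute with the deck group $\mu_d$ form a reductive $\mathbb Q$-group. Let $\mathbf G$ be the simply connected cover of the derived group of its identity component. Its factors are special unitary, symplectic and spin groups.

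Beauville [Be] proved that the monodromy on the first summand of $\mathbb H$ is arithmetic. Carlson and Toledo [CT] used the second summand to show that the kernel of the first is large, and they asked whether $\Phi$ is linear or residually finite. Lönne [Lö] found a presentation of the fundamental group of the discriminant complement. Hain [Ha, §10] asked whether $\pi_1(U)$ is essentially the product of its images in the mapping class groups of $M$ and $\widehat M$. More recently, Randal-Williams [RW] determined the smooth monodromy when $n=3$, and Salter [Sa] studied monodromy kernels for curves on surfaces.

These results concern particular representations of $\Phi$. In this paper we determine, up to commensurability, *all* its finite quotients and *all* its complex linear representations when $n$ is large. Throughout,
$$d\ge 3\quad\text{and}\quad n\ge n_0:=3\cdot 10^{12}.$$
We have not tried to optimize $n_0$, and we prove nothing for small $n$. Some bound is needed: for cubic surfaces, $\Phi$ maps onto a complex hyperbolic lattice [ACT] and Theorem 2 below fails.

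The *finite residual* $\Phi_\infty$ is the intersection of the finite index subgroups of $\Phi$. Our main result is a congruence subgroup property for the moduli space of hypersurfaces.

**Theorem 1.** *The finite residual $\Phi_\infty$ has finite index in $\ker\rho$, and $\rho(\Phi)$ is commensurable with the image of $\mathbf G(\mathbb Z)$. The étale fundamental group of $\mathscr H_{n,d}$ has an open subgroup isomorphic to an open subgroup of $\mathbf G(\widehat{\mathbb Z})$.*

Thus, after passing to one fixed finite cover, every finite étale cover of $\mathscr H_{n,d}$ is dominated by a level cover for $\mathbf G$. This implies superrigidity.

**Theorem 2.** *Let $\Phi'$ have finite index in $\Phi$. Every finite dimensional complex representation $W$ of $\Phi'$ agrees on a finite index subgroup with an algebraic representation of $\mathbf G$. In particular, $W$ is semisimple and $H^1(\Phi',W)=0$.*

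So every local system on every finite étale cover of $\mathscr H_{n,d}$ is rigid. The relative completion of $\Phi$ considered in [Ha, §10] has trivial prounipotent radical. The next consequence is proved for $n=3$ in [Ha] and posed there as a problem for $n>3$.

**Corollary 3.** *The image of $\Phi$ in the mapping class group $\Gamma_M$ meets the Torelli group $T_M$ in a finite group. The same holds for every smooth projective family, with simply connected fibers of dimension $\ge3$, over a finite étale cover of $\mathscr H_{n,d}$.*

By Theorem 1, the description of $\Phi$ suggested by Hain's question is correct for $\Phi/\Phi_\infty$. It is not correct for $\Phi$ itself.

**Corollary 4.** *The group $\Phi_\infty$ is infinite. So $\Phi$ is neither residually finite nor linear.*

The proof has three steps. In Sections 3 and 4 we write $\Phi$ as a quotient of the "braid group" of the poset $\{1,\dots,d-1\}^{n+1}$, and we identify $\rho$ with a quotient of its Burau representation. In Section 5 we show that one extra relation among six generators holds in every finite quotient. This is the main new point. In Section 6 we show that this relation forces the kernel of $\rho$ to be virtually central.

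Section 5 is motivated by spherical twists [ST], by reflection functors, and by the splitting of the direct image of a line bundle under $z\mapsto z^r$ on $\mathbb P^1$. None of these enters the proofs. The nilpotence argument in Section 6.1 resembles the analysis of the Moishezon–Teicher quotient of the braid group [Te]. The rest of Section 6 is modeled on proofs that $K_2$ is central [Mi, vdK]. Corollary 4 reflects the phenomenon discovered by Deligne [De].

## 2. Quick Review of Arithmetic Groups

We will see that each $\mathbb Q$-simple factor of $\mathbf G$ has $\mathbb Q$-rank at least 2. We use the following facts about such groups.

* **(A1)** In a $\mathbb Q$-simple group of real rank $\ge2$, arithmetic subgroups of the unipotent radicals of two opposite proper parabolic $\mathbb Q$-subgroups generate an arithmetic subgroup. This is due to Tits, Vaserstein, Raghunathan and Venkataramana; see [Ve, Thm. 1].
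* **(A2)** The congruence kernel of $\mathbf G$ is finite [Ra]. So the profinite completion of any sufficiently small arithmetic subgroup is an open subgroup of $\mathbf G(\widehat{\mathbb Z})$.
* **(A3)** Every finite dimensional complex representation of an arithmetic subgroup of $\mathbf G$ agrees on a finite index subgroup with an algebraic one [Ma].

The following is also standard.

**Lemma 2.1.** *If $K$ is open in $\mathbf G(\widehat{\mathbb Z})$, the continuous cohomology groups $H^i(K,\mathbb Q/\mathbb Z)$ are finite for $i=1,2$.*

*Proof.* By the Hochschild–Serre spectral sequence, we may assume that $K=\prod K_p$. For each $K_p$, finiteness follows from Lazard's comparison theorem [La] and Whitehead's lemmas. It remains to see that both groups vanish for $\mathbf G(\mathbb Z_p)$ when $p$ is large.

The group $\mathbf G(\mathbb F_p)$ is perfect with trivial multiplier [St]. The first congruence subgroup is pro-$p$, and its mod $p$ cohomology is the exterior algebra on the coadjoint module $\mathfrak g^*$ [La]. Finally, $\bigwedge^2\mathfrak g^*$ has no invariants, and $H^1(\mathbf G(\mathbb F_p),\mathfrak g^*)=0$ by [No, Thm. E]. Apply Hochschild–Serre again. ∎

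## 3. The Braid Group of a Poset

Write ${}^gx=gxg^{-1}$. We say that $x$ and $y$ *braid* if $xyx=yxy$. In that case ${}^xy={}^{y^{-1}}x$ and ${}^{xy}x=y$.

For a finite poset $S$, let $B(S)$ be the group with generators $t_p$, $p\in S$, and these relations:

1. $t_p$ and $t_r$ commute if $p,r$ are incomparable;
2. $t_p$ and $t_r$ braid if $p<r$;
3. $t_x$ commutes with $s_{pr}:={}^{t_p}t_r$ if $x<p<r$.

Given (2), relation (3) also says that $s_{xp}$ commutes with $t_r$. An element $x$ *does not separate* $p<r$ if it is below both, above both, or incomparable with both. We have
$${}^{s_{pr}}t_p=t_r,\qquad [s_{pr},t_x]=1\ \text{ if $x$ does not separate $p<r$}. \tag{3.1}$$
The map $t_p\mapsto t_p^{-1}$ is an isomorphism $B(S)\cong B(S^{op})$, so every statement has a dual.

Set $m=d-1$, $P=\{1,\dots,m\}^{n+1}$ and $B=B(P)$.

### 3.1. Standard families

Call a poset *small* if it has at most $10^6$ elements. A family of elements of $B$ indexed by a small poset $S$ is *standard* if it is conjugate to $(t_{\iota(p)})_{p\in S}$ for an order embedding $\iota:S\to P$. We use the same word for its images in quotients of $B$, and we denote its members by $t_p$.

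**Lemma 3.1.** *Every small poset has a standard family, unique up to conjugation. Consequently a standard family extends to any larger small poset.*

*Proof.* The indicator functions of the sets $\{x\ge p\}$ embed $S$ in a cube of dimension $|S|$. This gives existence.

Any embedding is already an embedding on some set of at most $|S|^2$ coordinates. A coordinate outside this set can be changed into any other monotone function by altering one value at a time. At each step the old and new images of the altered element are comparable, and no other element of the image separates them. By (3.1), the family changes by a conjugation. Since $n+1\ge 3|S|^2$, any two embeddings can be joined in this way, through a third that uses a disjoint set of coordinates. ∎

All the $t_p$ are conjugate, so the commutator subgroup $B'$ is normally generated by the elements $t_pt_r^{-1}$ with $p<r$. Each such pair extends to a standard chain $1<2<3<4$. The elements $t_1,s_{12},s_{23},s_{34}$ satisfy Artin's relations for the braid group on five strands, whose commutator subgroup is perfect. Hence **$B'$ is perfect**.

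**Lemma 3.2.** *Suppose that $o<b_1,\dots,b_j<b$, with the $b_i$ pairwise incomparable. Set*
$$\pi={}^{t_ot_{b_1}\cdots t_{b_j}}t_o,\qquad z={}^{t_ot_{b_1}\cdots t_{b_j}}t_b.$$
*Then ${}^z\pi=t_b$. The element $z$ commutes with $t_x$ if, for some $i$, the element $x$ separates neither $b_i<b$ nor any $o<b_l$ with $l\ne i$. If $j=2$, then $z$ commutes with $t_{b_1}$ and $t_{b_2}$, and $\pi={}^{(t_{b_1}t_{b_2})^{-1}}t_o$.*

*Proof.* Put $\sigma=\prod_{l\ne i}s_{ob_l}$, so that $t_ot_{b_1}\cdots t_{b_j}=\sigma t_ot_{b_i}$. Then $(\pi,z,t_b)$ is the conjugate of $(t_{b_i},s_{b_ib},t_b)$ by $\sigma$. The first two assertions follow from (3.1).

Now let $j=2$ and $i=1$. Then $t_{b_2}={}^\sigma t_o$ commutes with $z$, and so does $t_{b_1}$ by symmetry. Also $\pi={}^{t_{b_2}^{-1}t_ot_{b_2}}t_{b_1}={}^{t_{b_2}^{-1}t_{b_1}^{-1}}t_o$. ∎

### 3.2. The Burau representation

Let $\Lambda=\mathbb Z[q^{\pm1}]$, with $\bar q=q^{-1}$. Let $V$ be the free $\Lambda$-module on $P$, and let $V_S$ be the span of $S\subset P$. Define a sesquilinear form, antilinear in the first variable, by
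$$\langle p,p\rangle=1+q,\qquad \langle p,r\rangle=1\ \text{ and }\ \langle r,p\rangle=q\quad (p<r),$$
with incomparable elements orthogonal. Then $\langle w,v\rangle=q\overline{\langle v,w\rangle}$. The formula
$$t_p(v)=v-\langle p,v\rangle p$$
defines an action of $B$ by isometries. A conjugate ${}^gt_p$ is given by the same formula with $p$ replaced by its *root* $gp$. For example, $s_{pr}$ has root $r-p$.

A *hyperbolic pair* $(e,f)$ consists of two null vectors with $\langle e,f\rangle=1$. Let $H$ be its span. The group $\mathrm{Heis}(e)$ of isometries that fix $e$ and act trivially on $e^\perp/\Lambda e$ consists of the maps
$$E(w,\lambda):\quad f\mapsto f+w+\lambda e,\qquad v\mapsto v-q^{-1}\langle w,v\rangle e\quad (v\in e^\perp),$$
where $w\in H^\perp$ and $\langle w,w\rangle+\bar\lambda+q\lambda=0$. We call $w\in H^\perp\cong e^\perp/\Lambda e$ the *vector* of $E(w,\lambda)$. One has
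$$E(w,\lambda)E(w',\lambda')=E\big(w+w',\ \lambda+\lambda'-q^{-1}\langle w,w'\rangle\big),$$
$$[E(w,\lambda),E(w',\lambda')]=E(0,\bar\mu-q^{-1}\mu),\qquad \mu=\langle w,w'\rangle. \tag{3.2}$$
The values $\mu=q^i$, $i\ge1$, give a basis of the central subgroup $\{E(0,\lambda)\}$. If $g$ is an isometry with $ge=q^ie$, then conjugation by $g$ takes the vector $w$ to $q^{-i}gw$.

### 3.3. Coxeter elements

For $S\subset P$, let $c_S$ be the product of the $t_p$, $p\in S$, from left to right in any increasing order. Let $A_S$ be the matrix whose $(p,r)$ entry is 1 if $p\le r$ and 0 otherwise. Applying the factors one at a time gives
$$c_Sv=v-A_S^{-1}\big(\langle p,v\rangle\big)_{p\in S}. \tag{3.3}$$

Write $P=P_1\times\{1,\dots,m\}$ and $V=\bigoplus_{j=1}^mV_1\epsilon_j$, and put $\epsilon_0=0$. Set
$$c=c_P,\qquad c'=c_{P_1\times\{1,\dots,m-1\}},\qquad \tau=(c')^m,\qquad \nu=1+c+\dots+c^{m}.$$
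The Gram matrix of $V$ is $A_P+qA_P^t=A_P(1-c)$. With $T=qA_{P_1}^{-1}A_{P_1}^t$, formula (3.3) gives
$$c(v\epsilon_j)=Tv(\epsilon_{j-1}-\epsilon_m),$$
$$c'(v\epsilon_j)=Tv(\epsilon_{j-1}-\epsilon_{m-1})\quad (j<m),\qquad c'(v\epsilon_m)=v(\epsilon_m-\epsilon_{m-1}).$$
The map $\epsilon_j\mapsto\epsilon_{j-1}-\epsilon_m$ has order $d$, and $T$ is $(-1)^nq$ times its $n$th tensor power. So $c^d=T^d=(-1)^{nd}q^d$. Set
$$\theta=1-(-1)^{nd}q^d,\qquad I=\theta\Lambda,\qquad J=\nu V=\{v:\langle V,v\rangle\subset I\}.$$
The two descriptions of $J$ agree because $(1-c)\nu=\theta$. The submodule $J$ contains $IV$, and $B$ acts trivially on $J/IV$.

If $\alpha=v(\epsilon_m-\epsilon_{m-1})$, induction gives $(c')^i(v\epsilon_m)=\alpha+c\alpha+\dots+c^{i-1}\alpha$ for $1\le i\le m$. Also $c^m\alpha=-T^mv\epsilon_m$. Therefore
$$\tau(v\epsilon_j)=T^mv\epsilon_j\quad (j<m),\qquad \tau(v\epsilon_m)=T^mv\epsilon_m+\nu\alpha. \tag{3.4}$$
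In particular, $\tau$ and $c$ commute on $V/J$.

## 4. The Discriminant Complement

The next result is a variant, for a different distinguished basis, of part of Lönne's presentation [Lö].

**Proposition 4.1.** *There is a surjection $B\to\pi_1(U)$ that takes each $t_p$ to a meridian of the discriminant and kills $[\tau,c]$.*

*Proof.* Let $g$ be a monic polynomial of degree $d$ whose $m$ critical values have distinct heights (imaginary parts). Horizontal paths from the far right give $m$ transpositions, which are the edges of a tree on the $d$ sheets. Number them by height, so that the product of the loops in increasing order encircles all the critical values.

Let $\Omega\subset\mathbb C^m$ be the convex set of critical values in which any two edges with a common vertex keep their order of height. By Riemann's existence theorem, $g$ deforms over $\Omega$ with distinct critical points. The same theorem lets us choose $g$ so that the tree is a star.

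Take $g_1,\dots,g_{n+1}$ of this kind. The critical values of $f=\sum g_i(x_i)$ are $z_p=\sum z_{i,p_i}$, $p\in P$. The homogenization of $f-\lambda$ lies in $U$ exactly when $\lambda$ is not a critical value. For generic $f$, horizontal paths give meridians $t_p$.

These generate $\pi_1(U)$. Indeed, the punctured $\lambda$-line is the fiber of a fibration of a Zariski open subset of $U$, so the subgroup they generate is normal. It contains a meridian, and the discriminant is irreducible.

Suppose that $z_p$ and $z_r$ have equal height somewhere in $\prod\Omega_i$. At a generic such point we can change the real parts until $z_p=z_r$. The resulting hypersurface has two nodes, so $t_p$ and $t_r$ commute. It follows that the $t_p$ do not depend on the generic point of $\prod\Omega_i$, and that relation (1) holds.

Now suppose that $r$ covers $p$, say $p_i=j$ and $r_i=j+1$. Letting $z_{i,j}$ and $z_{i,j+1}$ collide produces an $A_2$ singularity, so $t_p$ and $t_r$ braid. Let their heights cross instead, by the Hurwitz move that replaces $t_r$ by $s_{pr}$ and fixes each $t_x$ with $x_i\ne j+1$. In the new tree of $g_i$, the new edge meets only edge $j$ and precedes it.

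If $x<p$, the critical values belonging to $t_x$ and $s_{pr}$ have equal height somewhere in the new $\prod\Omega_i$. For when $x_i<j$, their $i$th summands can differ by any amount. When $x_i=j$, the $i$th summands and the remaining summands differ in opposite directions. So $[t_x,s_{pr}]=1$.

Relations (2) and (3) follow by induction. If $p<r'<r$ and $r$ covers $r'$, conjugation by $s_{r'r}$ takes $t_{r'}$ to $t_r$ and fixes every $t_x$ with $x\le p$.

Finally, let $g_1,\dots,g_n$ degenerate to $x_i^d$. Then $c$ and $c'$ become loops in the space of forms $x_1^d+\dots+x_n^d+g(x_0,x_{n+1})$, which is a copy of $U_{0,d}$. There $\tau$ is the full twist on $d-1$ of the $d$ roots of $g$. This is trivial in the mapping class group of the sphere with $d$ marked points. The kernel of the map from $\pi_1(U_{0,d})$ to that group is central, since it comes from loops in the connected group $(\mathrm{GL}_2\times\mathbb C^*)/\mathbb C^*$. So $[\tau,c]=1$. ∎

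**Proposition 4.2.** *The $B$-modules $\mathbb H$ and $(V/J)\otimes\mathbb Q$ are isomorphic.*

*Proof.* Decompose $\mathbb H\otimes\mathbb C$ into eigenspaces $\mathbb H_\chi$, $\chi^d=1$, for the deck group. The Picard–Lefschetz formulas [CT] show that $t_p$ acts on $\mathbb H_\chi$ as $1-X_p$, where $X_p=u_p\otimes\lambda_p$ has rank at most one. With suitable indexing, $\lambda_p(u_p)=1+\zeta$ for $\zeta=(-1)^n\chi$. These $\zeta$ are the roots of $\theta$.

By [Ph], $\dim\mathbb H=m^{n+2}$. For the Fermat form, $\mathbb H_\chi$ is the sum of the characters $(a_0,\dots,a_{n+1})$ of $\mu_d^{n+2}$ with all $a_i\ne0$ and with prescribed sum. So the symmetry group $\mu_d^{n+2}\rtimes S_{n+2}$, and hence $B$, has non-abelian image on each $\mathbb H_\chi$. By Lemma 3.1, $X_p$ and $X_r$ do not commute when $p<r$. The braid relation then gives $\lambda_p(u_r)\lambda_r(u_p)=\zeta$.

Two commuting operators of rank one either annihilate each other or are proportional. Let $\hat 0$ be the least element of $P$. Proportionality is impossible for an incomparable pair of generators, and for the pair $t_{\hat0},s_{pr}$ with $\hat0<p<r$. In each case Lemma 3.1 supplies an element that commutes with exactly one member of the pair.

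Normalize so that $\lambda_{\hat0}(u_p)=1$ for $p\ne\hat0$. Since $\lambda_{\hat0}$ kills $t_pu_r=u_r-\lambda_p(u_r)u_p$, we get $\lambda_p(u_r)=1$ for $p<r$. Thus $p\mapsto u_p$ is an equivariant map $V|_{q=\zeta}\to\mathbb H_\chi$. Its kernel lies in the radical, which is $\ker(1-c)=\operatorname{im}\nu$.

The dimensions of these radicals add up to $m^{n+1}$, because they are the eigenspaces of the constant matrix $q^{-1}c$. So $V/J$ has rank $(d-1)m^{n+1}=\dim\mathbb H$. This gives an isomorphism over $\mathbb C$, and therefore over $\mathbb Q$. ∎

## 5. A Relation in Every Finite Quotient

Consider the poset on six elements whose order is generated by
$$o<p<b',\qquad o<r<b',\qquad o<b,\qquad a<b,\qquad a<b'.$$

**Theorem 5.1.** *In every finite quotient of $B$, a standard family for this poset satisfies*
$$\big[\,{}^{t_ot_a}t_b\,,\ {}^{t_pt_r}t_{b'}\,\big]=1. \tag{W}$$

The roots $b-o-a$ and $b'-p-r$ are orthogonal, so (W) also holds on $V$. For the rest of this section we work in a fixed finite quotient $Q$ of $B$.

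### 5.1. Cylinders

Let $k=100$ and $\kappa=(k,-k)$. Give $Z=\mathbb Z^2/\mathbb Z\kappa$ the order induced by the product order. The *level* of $\xi=(u,w)$ is $|\xi|=u+w$. Let $Z_l$ be the set of the $2k$ elements of level $l$ or $l+1$. Any family in $Q$ indexed by $Z_l$ extends uniquely to a family on $Z$ satisfying
$$t_{\xi+(1,1)}={}^{(t_{\xi+(1,0)}t_{\xi+(0,1)})^{-1}}t_\xi. \tag{5.1}$$
Translation by $(k,0)$ permutes the finite set of solutions. So there is an integer $\mu>0$ such that every solution is invariant under translation by $(\mu k,0)$.

Call $Z_l\times Z_{l'}$ a *torus*. We extend a family on a torus to $Z\times Z$ by applying (5.1) in the first variable and then in the second.

An element is *neutral* for a square $\{\xi,\xi+(1,0),\xi+(0,1),\xi+(1,1)\}$ if there is a pair of opposite edges that it does not separate.

**Lemma 5.2.** *Let $R$ be a finite poset, and let $S=X\sqcup((Z_l\cup Z_{l+1})\times R)$ be a small poset. Suppose that every element of $X$ is neutral for every square in $(Z_l\cup Z_{l+1})\times\{\eta\}$, for all $\eta\in R$. Then a family on $S$ that satisfies (5.1) in the first variable is standard on $X\sqcup(Z_l\times R)$ if and only if it is standard on $X\sqcup(Z_{l+1}\times R)$.*

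*Proof.* Replace the bottom vertex of each square by its top vertex, one square at a time, treating larger $\eta$ first. At each step, every other element present is comparable with none of the square, with exactly one edge, or with all of it. So it is neutral. By Lemma 3.2 with $j=2$, each step takes standard families to standard families. The steps are invertible and commute with conjugation, which gives the converse. ∎

Consider a formal sum $\sum_{i=1}^j\langle\xi_i,\eta_i\rangle$ of points of $Z\times Z$, with $j\le6$. Form a poset from $j$ mutually incomparable copies of $Z_{20}\times Z_{20}$ and two further incomparable elements $o$ and $a$. Put $o$ below all the copies. Put $a$ below $(\xi,\eta)$ exactly when $\xi\ge0$ and $\eta\ge0$.

Take a standard family for this poset. Extend its $i$th torus to $Z\times Z$, and let $u_i$ be the value at $(\xi_i,\eta_i)$. The $u_i$ commute with one another. To the formal sum we attach the conjugacy class of the pair
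$$\big(t_a,\ {}^{t_ou_1\cdots u_j}t_o\big). \tag{5.2}$$
The empty sum gives a commuting pair. We write $\approx$ when two sums give the same class. Each rule below may be applied to part of a sum, provided that no sum in its derivation has more than six terms.

### 5.2. The splitting rule

Let $r\in\{1,2,3\}$. Let $\phi_1,\phi_2:\mathbb Z\to\mathbb Z$ be non-decreasing maps with
$$\phi_i(0)=0,\qquad \phi_i(u+k)=\phi_i(u)+rk,\qquad |\phi_i(u)-ru|\le1.$$
Put $\psi_i(y)=\max\{u:\phi_i(u)\le y\}$, so that $|\psi_i(y)-y/r|\le1$. Write $\phi=\phi_1\times\phi_2$ and $\psi=\psi_1\times\psi_2$. Then $\phi$ induces a monotone map $Z\to Z$, which we say has *degree* $r$. For $\xi\in\mathbb Z^2$ and $x\in Z$,
$$\phi(x)\le\xi\ \text{ in }Z\iff x\le\psi(\xi+j\kappa)\ \text{ in $Z$ for some }1\le j\le r. \tag{5.3}$$

**Lemma 5.3.** *One has $\langle\xi,\eta\rangle\approx\sum_{j=1}^r\langle\psi(\xi+j\kappa),\eta\rangle$. The same holds in the second variable.*

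*Proof.* Call the two full sums *old* and *new*. For each old term take a *source* copy of $Z\times Z$. For each old term and each new term take a *target* copy. Map each source to the target of its old term, and to the targets of the new terms arising from that term. All these maps are the identity, except that the map to the old target of the term being split is $\phi\times\mathrm{id}$.

Put a source point below a target point if its image is at most that point. Add an element $v$ above the sources only, and an element $o$ below the targets only.

Start with a standard family on $o$, $v$, the source tori $Z_0\times Z_0$ and the target tori $Z_{20}\times Z_{20}$. There are at most 18 tori, each with $4\cdot10^4$ elements, so all the posets we use are small.

Apply the dual of Lemma 3.2 to $v$ and the origins of the sources. It gives a word $a^*$ in the corresponding elements such that $a^*$, $t_o$ and the target tori form a standard family, with $a^*$ in the role of $t_a$. So the old and new sums are represented by pairs $(a^*,\pi)$ and $(a^*,\pi')$ as in (5.2).

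We now slide the tori, first in the first variable and then in the second. For a source at $Z_l$ that maps with degree $r$ to a target at $Z_L$, call $L-rl$ the *gap*. We claim that Lemma 5.2 applies to any single slide for which all gaps stay in $[7,50]$.

All the level differences involved are less than $k$. So each comparison is witnessed by at most one lift, and we may argue in $\mathbb Z^2$. There are only two ways for an element not to be neutral.

* A source point lies below only the top of a target square. Then its image is that top, which has level $L+2$. But its image has level at most $rl+5$.
* A target point lies above only the bottom $x$ of a source square. Then it is at most $\phi(x+(1,1))-(1,1)$, which has level at most $rl+6<L$.

Both are impossible, which proves the claim.

Slide each old target to the level $L$ of its marked point, its source to $l=\lfloor L/r\rfloor-12$, and each new target to the level of its marked point. The final gaps lie in $[10,39]$. To get there, move each source one step at a time, restoring its gaps to 20 after each step, and then adjust the targets. We obtain a standard family that contains all the old and new $u_i$. Since (5.1) is invertible, $a^*$ is a word in $t_v$ and the final source tori.

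Apply Lemma 3.2 to $o$ and the old marked points. It shows that the final source tori, $t_v$ and $\pi$ form a standard family. In it, $\pi$ lies above exactly those source points that are below an old marked point. The same holds for $\pi'$ and the new marked points, because uniqueness of lifts shows that each source point is below at most one of them.

By (5.3), these two posets are the same. By Lemma 3.1, some element conjugates $\pi$ to $\pi'$ while centralizing $t_v$ and the source tori. It therefore centralizes $a^*$. ∎

Suppose that $k\nmid u_0$. Take $r=1$ and $\phi_2=\mathrm{id}$. Let $\phi_1(u)=u+1$ when $u\equiv u_0 \bmod k$, and $\phi_1(u)=u$ otherwise. Lemma 5.3 then lets us replace $(u_0,w)$ by $(u_0-1,w)$. The same applies to $w$. So a point $\xi=(u,w)$ matters only through the integer
$$x(\xi)=\lfloor u/k\rfloor+\lfloor w/k\rfloor+1.$$
Write $[x(\xi),x(\eta)]$ for $\langle\xi,\eta\rangle$. We have three rules.

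* **(R1)** $[x,y]$ depends only on $x$ and $y$ modulo $\mu$.
* **(R2)** $[x,y]\approx\sum_{i=0}^{r-1}\big[\lfloor (x+i)/r\rfloor,y\big]$ for $r=2,3$, and likewise in $y$.
* **(R3)** $[0,y]\approx0$.

Rule (R1) is periodicity. Rule (R2) is Lemma 5.3 with $\phi_i(u)=ru$ and $\xi=(k(x-1),0)$. For (R3), take $\xi=(-1,21)\in Z_{20}$. No point of $\{\xi\}\times Z_{20}$ is above $a$, so the corresponding $u_i$ commutes with $t_a$. Conjugating (5.2) by $t_ou_i^{-1}t_o^{-1}$ removes it.

### 5.3. Proof of Theorem 5.1

Put $\omega(y)=[1,y]+[-1,y]$. We first show that $\omega(1)\approx0$. Choose $j\ge1$ such that $2^j$ and $3^j$ are idempotent modulo $\mu$.

Let $r\in\{2,3\}$. Rule (R2) gives
$$[rx,y]\approx[x,ry],\qquad [rx+1,y]\approx[(r-1)x+1,y]+[x,y].$$
Suppose that $r^j\mid y$. The first formula and (R1) show that $[x,y]$ depends on $x$ only through $r^jx\bmod\mu$. The same is true of $[x,ry]$. Take $x=-r^{j-1}$, so that $r^j(rx+1)\equiv0$. Then
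$$0\approx[rx+1,ry]\approx[(r-1)x+1,ry]+[x,ry]\approx[(r-1)rx+r,y]+[rx,y]\approx\omega(y).$$
This derivation uses at most four terms at a time, so it remains valid in the presence of two more.

Consequently, if $3^j\mid z$, then
$$\omega(2z+1)\approx\omega(z+1)+\omega(z)\approx\omega(z+1).$$
By iteration, $\omega(2^jz+1)\approx\omega(z+1)$. Choose $z$ divisible by $3^j$ and by the odd part of $\mu$, with $z\equiv-1\bmod 2^j$. Then $\mu\mid 2^jz$ and $2^j\mid z+1$. Hence
$$\omega(1)\approx\omega(2^jz+1)\approx\omega(z+1)\approx0.$$

It remains to identify the pair attached to $\omega(1)$. Put $\eta=(0,20)$. Represent $[1,1]$ by $(\eta,\eta)$. This is a vertex $b$ of the initial torus, and it lies above $a$ and $o$.

Represent $[-1,1]$ by $((-1,-1),\eta)$. Only $Z\times\{\eta\}$ is involved in computing its value. By Lemma 5.2 we may slide from $Z_{20}$ down to $Z_{-1}$, since $a$ is neutral for every square on the way. (None of them has top $0$.) In $Z_{-1}$, the only element above $a$ is $b'=0$. With $p=(-1,0)$ and $r=(0,-1)$, we obtain the poset of the theorem.

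By (5.1), the value at $(-1,-1)$ is $u={}^{t_pt_r}t_{b'}$. It braids with $t_o$, as one sees by discarding $a$ and sliding once more. Since $\omega(1)\approx0$, the element $t_a$ commutes with ${}^{t_bu}t_o={}^{t_bt_o^{-1}}u$. So $u$ commutes with ${}^{t_ot_b^{-1}}t_a={}^{t_ot_a}t_b$. ∎

## 6. The Kernel of the Burau Representation

Let $G$ be the quotient of $B$ by (W). It acts on $V$. For $S\subset P$, let $G_S$ be the subgroup generated by the $t_p$, $p\in S$.

### 6.1. Small subsets

**Proposition 6.1.** *If $|S|\le10^5$, then every element of $G_S$ that acts trivially on $V$ is central in $G$.*

*Proof.* We may add any one element of $P$ to $S$, so it suffices to show that such an element commutes with $G_S$. By Lemma 3.1 we may freely adjoin a few elements to any poset below. In particular, we assume that $S$ is connected and contains a chain of three elements.

Adjoin $o,a,b,b',h$, with the order generated by
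$$o<S<b',\qquad o<b,\qquad a<b,\qquad a<b',\qquad h<b.$$
After a conjugation, we may regard this poset as a subset of $P$. Set $u={}^{t_ot_a}t_b$ and $y=t_{b'}u$.

*Step 1. For $p,r\in S$:*

* (Y1) $y$ commutes with $s_{pr}$ if $p<r$;
* (Y2) $(t_py)^2$ commutes with $t_p$;
* (Y3) ${}^yt_p$ commutes with $t_r$ if $p,r$ are incomparable.

The first follows from (3.1). Since $u={}^{t_at_b^{-1}}t_o={}^{t_ot_b^{-1}}t_a$, the element $u$ braids with $t_p$ and with $s=s_{pb'}$. As $t_py=st_pu$, we get
$${}^{t_py}t_p={}^su={}^{u^{-1}}s={}^{(t_py)^{-1}}t_p,$$
which is (Y2). By (W), the element ${}^{t_p^{-1}}u={}^ut_p$ commutes with ${}^{t_r}t_{b'}={}^{t_{b'}^{-1}}t_r$. This is (Y3).

*Step 2. A subgroup normalized by $G_S$.* Set $y_p={}^{t_p}y$ and $x_p=y_py^{-1}=t_p({}^yt_p)^{-1}$. Let $N_p$ be generated by the ${}^{y^i}x_p$, $i\in\mathbb Z$, and let $N$ be generated by all the $N_p$.

Relation (Y2) reads $t_p\cdot{}^yt_p={}^yt_p\cdot{}^{y^2}t_p$. So $y$ normalizes $R_p=\langle t_p,{}^yt_p\rangle$, and $N_p\subset R_p$. By (Y3), $R_p$ and $R_r$ commute when $p,r$ are incomparable.

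By (Y2), $t_p$ commutes with $yy_p$. So ${}^{t_p}y_p=y_p^{-1}yy_p$ and ${}^{t_p^{-1}}y={}^yy_p$. If $p<r$, then $t_pt_r=t_rs_{pr}$ and $t_rt_p^{-1}=t_p^{-1}s_{pr}$. So (Y1) shows that $t_p$ commutes with $y_r$ and that $t_r$ commutes with ${}^yy_p$. Equivalently,
$${}^{t_p}x_r=x_rx_p^{-1},\qquad {}^{t_r}({}^yx_p)={}^yx_p\cdot x_r^{-1}\qquad(p<r). \tag{6.1}$$
Thus conjugation by each $t_r^{\pm1}$ takes $y$ and every $y_p$ into $Ny$. Hence $G_S$ normalizes $N$. Likewise $t_p$ normalizes $N_p$.

*Step 3. The group $[N,N]$ is central in $R=\langle R_p:p\in S\rangle$.* Suppose that $p<r<r'$. Adjoin $z<r'$, incomparable with $p$ and $r$. Both $s_{rr'}$ and $w={}^yx_z$ centralize $R_p$. By (6.1), ${}^{s_{rr'}}w=w\,x_rx_{r'}^{-1}$. So $x_rx_{r'}^{-1}$ centralizes $R_p$, and so do its conjugates by powers of $y$.

Inverting $y$ and all the $t_p$ preserves (Y1)–(Y3) for the opposite poset, and it inverts each $x_p$. So, dually, $x_{p'}^{-1}x_p$ and its conjugates by powers of $y$ centralize $R_r$ when $p<p'<r$.

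It follows that the commutator $[({}^{y^i}x_r)^{-1},{}^{y^j}x_p]$, for $p<r$, is unchanged when $p$ or $r$ is replaced by a comparable element, as long as the inequality persists. Adjoin to $S$ a bottom $0$, a top $1$, and elements $0<p_0<r_0<1$ with $p_0,r_0$ incomparable with $S$. The moves
$$(p,r)\to(p,1)\to(0,1)\to(p_0,1)\to(p_0,r_0)$$
show that this commutator is independent of $p<r$ and is central in $R$.

So $N_p$ and $N_r$ commute modulo the center of $R$ whenever $p\ne r$. For $r$ comparable with $p$, formula (6.1) gives $w\in N_r$ with ${}^{t_p}w=wx_p^{-1}$. Both $w$ and ${}^{t_p}w$ centralize $N_p$ modulo the center. Hence so does $x_p$, and $N_p$ is abelian modulo the center.

*Step 4. The group $N$ acts faithfully on $V$.* Put $e=qb'+b-o-a$. A direct computation shows that $e$ is null and orthogonal to $V_S$, that $\langle h,e\rangle=1$, and that
$$y(e)=qe,\qquad y(p)=p+e\quad(p\in S).$$
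So ${}^{y^i}x_p$ acts as an element of $\mathrm{Heis}(e)$ with vector $q^{-i}p$. Therefore $N/[N,N]\cong V_S$, equivariantly for $G_S$.

The commutator is a $G_S$-invariant, skew, biadditive map $\beta:V_S\times V_S\to[N,N]$. It vanishes on multiples of incomparable elements. By Step 3, $\beta(q^ip,q^jr)$ is independent of the pair $p<r$. The full twists of chains with two and three elements act on their spans as $q^3$ and $q^4$. So this value depends only on $j-i$. Call it $\beta_{j-i}$.

The element $t_pt_rt_p$ takes $p$ to $q^2r$ and $r$ to $qp$, which gives $\beta_i=\beta_{1-i}^{-1}$. Invariance under $t_p$ expresses each $\beta(q^ip,q^jp)$ in terms of the $\beta_i$. Thus the $\beta_i$ with $i\ge1$ generate $[N,N]$. By (3.2), their images in $\mathrm{Heis}(e)$ are independent. This proves faithfulness.

*Step 5.* Suppose that $g\in G_S$ acts trivially on $V$. By Steps 2 and 4 it centralizes $N$. It also commutes with $t_h$. Now $t_h$ commutes with $t_p$ and braids with $t'={}^yt_p={}^{t_{b'}t_p^{-1}t_ot_a}t_b$. Hence ${}^{x_p^{-1}}t_h={}^{t'}t_h={}^{t_h^{-1}}t'$. So $t'$ and $t_p=x_pt'$ lie in $\langle x_p,t_h\rangle$, and $g$ commutes with $t_p$. ∎

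From now on, **replace $G$ by its quotient by the central elements that act trivially on $V$**. Then $G_S$ acts faithfully whenever $|S|\le10^5$. Call an element *local* if it lies in some $G_S$ with $|S|\le1000$. A relation among at most 100 local elements can be checked on $V$.

### 6.2. Root subgroups

Let $C$ be the poset on seven elements whose order is generated by
$$o<p<b',\quad o<b,\quad a<b,\quad a<b',\quad a<h_1,\quad h_2<b'.$$
Apply $t_{h_2}t_{h_1}^{-1}$ to the null vector of Step 4. This fixes $p$ and gives
$$e=q(b'-h_2)+(b-o)+(h_1-a).$$
So $G_C$ contains elements of $\mathrm{Heis}(e)$ with vector $\lambda p$, for all $\lambda\in\Lambda$. Since $\langle b'-p,e\rangle=-q$, the vector $f=-q^{-1}s_{pb'}(e)$ completes $e$ to a hyperbolic pair. The coefficients of $e$ sum to zero, as do those of $f$.

The poset $C$ embeds in a 9-dimensional cube, avoiding its top and bottom. Stacking such cubes gives copies $C_1<C_2<\dots<C_\ell$ of $C$ in $P\setminus\{\hat0\}$, with $\ell=\lfloor (n+1)/9\rfloor(d-2)\ge100d$. Let $(e_i,f_i)$ be their hyperbolic pairs, with spans $H_i$.

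Say that $z\in P$ *splits* $C_i$ unless it is above all of $C_i$, below all of it, or incomparable with all of it. If $z$ does not split $C_i$, then $z\perp H_i$. Since the $C_i$ form a chain, each $z$ splits at most two of them.

**Lemma 6.2.** *There is a subgroup $N(e_i)\subset G$ that maps isomorphically onto $\mathrm{Heis}(e_i)$. It is generated by local elements, it contains all local elements that act in $\mathrm{Heis}(e_i)$, and it is normalized by all local elements that preserve $\Lambda e_i$. The same holds for $f_i$.*

*Proof.* Suppose that $S$ contains $\hat0$ and at least three of the $C_j$, including $C_i$. Let $M_i\subset e_i^\perp\cap V_S$ be the submodule of those $w$ all of whose multiples are, modulo $e_i$, vectors of elements of $G_S$. It is stable under the stabilizer of $e_i$ in $G_S$, and it contains $p\in C_i$.

Applying $t_{\hat0}$ shows that $\hat0\in M_i$. Applying $t_z$ then shows that $z\in M_i$ whenever $z\in S$ does not split $C_i$. In particular, $H_j\subset M_i$ for the other $C_j\subset S$.

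If $w\in M_j$ and $w\perp e_i$, an element of $G_S$ acting in $\mathrm{Heis}(e_j)$ with vector $w$ fixes $e_i$ and takes $f_j$ to $f_j+w$ modulo $e_j$. So $M_j\cap e_i^\perp\subset M_i$. For $z$ splitting $C_i$, choose a $C_j\subset S$ that it does not split. Then $z-\langle e_i,z\rangle f_i\in M_j\cap e_i^\perp$. Hence $M_i=e_i^\perp\cap V_S$. By (3.2), $G_S$ realizes every $E(w,\lambda)$ with $w\in V_S$.

Fix such a set $S$ with 22 elements. For $z\in P$, let $N_z$ consist of the elements of $G_{S\cup\{z\}}$ that act in $\mathrm{Heis}(e_i)$. Let $N(e_i)$ be generated by all the $N_z$. Checking on $V$, we see that these groups commute modulo their common central subgroup $\{E(0,\lambda)\}$. So each element of $N(e_i)$ is a product with one factor from each $N_z$.

If this product acts trivially, then for $z\notin S$ the $z$-coefficient of the vector of the $z$th factor vanishes. All the factors then lie in $G_S$, so the product is trivial. The remaining assertions can be checked on $V$. For $f_i$, conjugate by $s_{pb'}$. ∎

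Let $x_{ij}\in N(e_i)\cap N(f_j)$ be the local element with $e_j\mapsto e_j+e_i$ and $f_i\mapsto f_i-f_j$. These elements satisfy the Steinberg relations and $(x_{12}x_{21}^{-1}x_{12})^4=1$. By [Mi, Cor. 10.3], they generate a copy of $\mathrm{SL}_\ell(\mathbb Z)$ in $G$.

A *plane* is a pair $(e,f)=\gamma(e_1,f_1)$ with $\gamma\in \mathrm{SL}_\ell(\mathbb Z)$. Equivalently, $e\in\bigoplus\mathbb Ze_i$, $f\in\bigoplus\mathbb Zf_i$ and $\langle e,f\rangle=1$. Define $N(e)$ and $N(f)$ by conjugating with $\gamma$. This is unambiguous, because the stabilizer $\mathrm{SL}_{\ell-1}(\mathbb Z)$ is generated by local elements. An element is *adapted* to the plane if it normalizes $N(e)$ and $N(f)$.

Call $v\in V$ *short* if the values $\langle e_i,v\rangle$ and $\langle f_i,v\rangle$ generate a subgroup of $\Lambda$ of rank at most $5d$. The vectors of a plane are short. So is any vector whose coefficients involve only $q^0,\dots,q^{d+1}$.

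**Any six short vectors are orthogonal to a common plane.** Indeed, they cut out direct summands of corank at most $30d$ in $\bigoplus\mathbb Ze_i$ and in $\bigoplus\mathbb Zf_i$. Since $\ell>60d$, the pairing between these summands is non-zero modulo every prime. So it takes the value 1.

**Lemma 6.3.** *Let $G'$ be a quotient of $G$ that acts on a quotient $V'$ of $V/I'V$, where $I'=\overline{I'}$ is an ideal. Suppose that the image of $N(e_1)$ in $G'$ acts faithfully on $V'$. Let $t$ be obtained from a generator by successive conjugations by generators and their inverses, and suppose that all the successive roots are congruent modulo $I'$ to short vectors. Then, in $G'$, the element $t$ is adapted to every plane that is orthogonal to its root modulo $I'$.*

*Proof.* Orthogonality is understood modulo $I'$. Let $v$ be the root of $t$. We first show that if $t$ is adapted to one plane orthogonal to $v$, then it is adapted to all of them.

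Any two such planes are orthogonal to a third such plane. So we may assume that they are orthogonal to each other, and then that they are $(e_1,f_1)$ and $(e_2,f_2)$. The element $t$ commutes with $x_{12}\in N(e_1)$ and $x_{21}\in N(f_1)$ on $V'$. By faithfulness, it commutes with them in $G'$. The group they generate carries the first plane to the second. So $t$ is adapted to the second.

Each generator $t_p$ is adapted to some $(e_i,f_i)$ orthogonal to $p$, by Lemma 6.2. If the assertion holds for $t$, then ${}^{t_p^{\pm1}}t$ is adapted to a plane orthogonal to both $v$ and $p$. The result follows by induction. ∎

### 6.3. The relation at infinity

Let $G^*$ be the quotient of $G$ by $[\tau,c]$. It acts on $V/J$. For a plane $(e,f)$ with span $H$, let $L$ be the kernel of $N(e)\to G^*$, and let $Y\subset H^\perp$ be its group of vectors. If $E(w,\lambda)\in L$, then $w\in J$ and $\lambda\in I$.

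**Lemma 6.4.** *One has $Y=J\cap H^\perp$.*

*Proof.* For $p\in P_1$, let $s=s_{(p,m-1),(p,m)}$, with root $\alpha=p(\epsilon_m-\epsilon_{m-1})$. The elements $t'={}^{\tau c}s$ and $t''={}^{c\tau}s$ agree in $G^*$. By (3.4), their roots are $v$ and $v+j_p$, where
$$v=\pm q^dp(\epsilon_{m-1}-\epsilon_{m-2}),\qquad j_p=c\nu\alpha.$$
The vectors $j_p$ generate $J/IV$, since the $c^i\alpha$ span $V$ and $c\nu\equiv\nu$ modulo $I$.

Each of $\tau c$ and $c\tau$ is a product of $d$ Coxeter elements. By (3.3), all the intermediate roots involve only $q^0,\dots,q^d$. So Lemma 6.3 applies with $G'=G$, $V'=V$ and $I'=0$. Choose the plane orthogonal to $v$ and $j_p$. Then $t'$ and $t''$ normalize $N(e)$, and $Y$ contains
$$(t'-t'')w=\langle v,w\rangle j_p+\langle j_p,w\rangle(v+j_p) \tag{6.2}$$
for all $w\in H^\perp$. Projecting to $H^\perp$, the same holds for all $w\in V$.

Suppose first that there is an $r>p$ in $P_1$, and take $w=r(\epsilon_m-\epsilon_{m-1})$. Then $w\perp v$. The Gram matrix takes $j_p$ to
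$$\theta A_Pc\alpha=-q\theta A_P^t\alpha=q\theta(A_{P_1}^tp)\epsilon_{m-1},$$
so $\langle w,j_p\rangle=-q\theta$. Applying (6.2) to the multiples of $w$ gives $I(v+j_p)\subset Y$.

Choose a second plane $(e',f')$ orthogonal to $H$, $v$ and $j_p$. The elements of $N(e')$ and $N(f')$ that fix $H$ normalize $N(e)$. Indeed, after moving the two planes to $H_1$ and $H_2$, they are products of local elements that fix $H_1$. So they preserve $Y$.

The root $v+j_p$ pairs to 1 with some vector orthogonal to both planes. Hence $Y$ contains $Ie'$ and $If'$. Applying $N(e')$ to $If'$ now gives $IH^\perp\subset Y$. By conjugation, this holds for every plane.

For arbitrary $p$, formula (6.2) then gives $\Lambda j_p\subset Y$ for a suitable plane. Since $\mathrm{SL}_\ell(\mathbb Z)$ is transitive on planes and acts trivially on $J/IV$, we get $J\subset Y+IV$ for every plane. Project to $H^\perp$. ∎

Let $\mathfrak m=(2,q-1)\subset\Lambda$.

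**Lemma 6.5.** *An element of $N(e_1)$ that acts trivially on $V/\mathfrak m^2J$ lies in $L$.*

*Proof.* We show that $E(w,\lambda)\in L$ whenever $w\in\mathfrak m^2J$ and $\lambda\in\mathfrak mI$.

First let $w=0$. Then $\lambda$ is fixed by the involution $\iota\lambda=-q^{-1}\bar\lambda$. This involution permutes the basis $q^i\theta$ of $I$ up to sign, with at most one fixed index. The condition $\lambda\in\mathfrak mI$ says that the coefficients of $\lambda$ in this basis have even sum. So $\lambda\in(1+\iota)I$. By (3.2) and Lemma 6.4, $E(0,\lambda)\in[L,N(e_1)]\subset L$.

Next consider the element $y$ of Section 6.1. It multiplies its null vector $e$ by $q$. It acts trivially on $e^\perp/\Lambda e$, because $(y-1)V\subset\Lambda e+\Lambda b'$ and $\langle e,b'\rangle\ne0$. Transport $y$ to $e_1$ and correct it by an element of $N(e_1)$. We get a local element that acts as $q$ on $H_1$ and trivially on $H_1^\perp$. Hence $L$ is stable under $E(w,\lambda)\mapsto E(qw,\lambda)$.

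For $w\in\mathfrak mJ\cap H_1^\perp$, choose $E(w,\lambda)\in L$. The elements $E(w,\lambda)^2$ and $E(qw,\lambda)E(w,\lambda)^{-1}$ of $L$ have vectors $2w$ and $(q-1)w$. Their second entries lie in $\mathfrak mI$. Taking products, every $w\in\mathfrak m^2J\cap H_1^\perp$ is the vector of an element of $L$ with second entry in $\mathfrak mI$. This reduces us to the case $w=0$. ∎

**Theorem 6.6.** *Let $\overline B$ be the quotient of $B$ by (W) and $[\tau,c]$. The kernel of its action on $V/J$ has a finite index subgroup that centralizes $[\overline B,\overline B]$.*

*Proof.* Let $\mathcal E\subset G$ be generated by $N(e_1)$ and $N(f_1)$. It contains $\mathrm{SL}_\ell(\mathbb Z)$, so it is generated by $N(e)$ and $N(f)$ for any plane. Each $t_p$ is adapted to some plane, so $\mathcal E$ is normal.

It contains the element $x_p$ of Section 6.1. By Step 5 there, $t_h$ both commutes and braids with $t_p$ in $G/\mathcal E$, so the two are equal. By Lemma 3.1, all the generators are equal in $G/\mathcal E$. Thus $\mathcal E\supset[G,G]$.

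Put $V'=V/\mathfrak m^2J$ and $I'=\mathfrak m^2I$. Let $G'$ be the image of $G$ in $G^*\times \mathrm{GL}(V')$. By Lemma 6.5, the faithfulness hypothesis of Lemma 6.3 holds. Since $(q-1)^2\theta\in I'$, every vector is congruent modulo $I'$ to a short one.

Suppose that $g\in G'$ acts trivially on $V'$. By Lemma 6.3, $t_p$ and ${}^gt_p$ are adapted to a common plane. So $[g,t_p]$ normalizes $N(e)$ and $N(f)$ and acts trivially on $V'$. It therefore centralizes them, and hence it centralizes $[G',G']$. Since $[G',G']$ is perfect, the three subgroups lemma shows that $g$ itself centralizes $[G',G']$.

The group $\overline B$ is a central extension of $G^*$. A second use of the three subgroups lemma shows that the image in $\overline B$ of $\ker(B\to \mathrm{GL}(V'))$ centralizes $[\overline B,\overline B]$. This image has finite index in the kernel of the action on $V/J$, because $V'$ is a finitely generated abelian group and $J/\mathfrak m^2J$ is finite. ∎

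## 7. Proofs of the Main Results

**Proof of Theorem 1.** The module $(V/J)\otimes\mathbb Q$ carries a non-degenerate form over $(\Lambda/I)\otimes\mathbb Q$, which is a product of cyclotomic fields. Its special isometry group is a product of $\mathbb Q$-simple groups, each of $\mathbb Q$-rank at least $\ell$. The factor is orthogonal at $q=1$, symplectic at $q=-1$, and unitary otherwise.

The determinants of the $t_p$ are roots of unity, so a finite index subgroup of the image of $B$ lies in this group. By Lemma 6.2, the image of $B$ contains the images of $\mathrm{Heis}(e_1)$ and $\mathrm{Heis}(f_1)$. These are arithmetic subgroups of opposite unipotent radicals. By (A1), applied to each factor, the image of $B$ is arithmetic. Proposition 4.2 identifies this image with $\rho(\Phi)$, and it identifies the special isometry group, factor by factor, with the image of $\mathbf G$.

Since $\rho(\Phi)$ is residually finite, $\Phi_\infty\subset\ker\rho$. Put $\overline\Phi=\Phi/\Phi_\infty$ and $K=\ker\rho/\Phi_\infty$. By Proposition 4.1 and Theorem 5.1, $\overline\Phi$ is a quotient of $\overline B$. Its commutator subgroup $D$ is perfect. It has finite index, since $H_1(U)=\mathbb Z$ and $\pi_1(\mathrm{GL}_{n+2})$ has non-zero image there.

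By Theorem 6.6, the centralizer of $D$ in $K$ has finite index in $K$. It is closed in the profinite topology of $\overline\Phi$. So there is a finite index normal subgroup $\Phi_1\subset D$ such that $K_1=K\cap\Phi_1$ is central in $D$. By (A2), we may also assume that $\Gamma_1=\Phi_1/K_1$ is an arithmetic subgroup of $\mathbf G$ whose profinite completion is open in $\mathbf G(\widehat{\mathbb Z})$.

The group $\Gamma_1$ has finite abelianization, so $\mathrm{Hom}(\Phi_1,\mathbb Q)$ embeds in $\mathrm{Hom}(K_1,\mathbb Q)$. Hence $D$ acts trivially on it. By transfer, it equals $\mathrm{Hom}(D,\mathbb Q)=0$. So the finitely generated group $\Phi_1$ has finite abelianization.

Let $\overline K_1$ be the closure of $K_1$ in the profinite completion $\widehat\Phi_1$. It is central, and there is an exact sequence
$$H^1(\widehat\Phi_1,\mathbb Q/\mathbb Z)\to \mathrm{Hom}(\overline K_1,\mathbb Q/\mathbb Z)\to H^2(\widehat\Gamma_1,\mathbb Q/\mathbb Z).$$
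We have just seen that the left term is finite, and the right term is finite by Lemma 2.1. So $\overline K_1$ is finite. Since $\Phi_1$ is residually finite, $K_1$ and $K$ are finite.

After shrinking $\Phi_1$ we have $K_1=1$. Then $\widehat\Phi_1=\widehat\Gamma_1$ is open both in $\widehat\Phi=\pi_1^{\text{ét}}(\mathscr H_{n,d})$ and in $\mathbf G(\widehat{\mathbb Z})$. ∎

**Proof of Theorem 2.** The finite residual of $\Phi'$ is $\Phi_\infty$. Finitely generated linear groups are residually finite, so $\Phi_\infty$ acts trivially on $W$. A finite index subgroup of $\Phi'/\Phi_\infty$ is an arithmetic subgroup of $\mathbf G$, and (A3) applies.

A representation that is semisimple on a finite index subgroup is semisimple. Since this holds for every $W$, all extensions split, and $H^1(\Phi',W)=0$. ∎

**Proof of Corollary 3.** By Sullivan [Su, §13] (see [Ha, §6]), the mapping class group of the fiber has a linear representation with finite kernel in which the Torelli group acts unipotently. By Theorem 2, this representation is semisimple on the monodromy group. A normal subgroup that acts unipotently on a semisimple module acts trivially. ∎

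**Proof of Corollary 4.** By Theorem 1, it suffices to show that $\ker\rho$ is infinite. Choose a non-real $\chi$. The flat hermitian bundle $\mathbb H_\chi$ has a maximal positive subbundle, unique up to homotopy. Its first Chern class is a non-zero multiple of the invariant Kähler class in $H^2(\rho(\Phi);\mathbb R)$. This class is non-zero by Borel's theorem [Bo] that invariant forms inject into the cohomology of an arithmetic group in degrees that are small compared with the $\mathbb Q$-rank.

Over $U$, the positive subbundle can be taken to be a sum of Hodge bundles. These are algebraic and $\operatorname{Pic}U=0$. So the class vanishes in $H^2(\pi_1(U);\mathbb R)\subset H^2(U;\mathbb R)$.

The map $H^2(\Phi;\mathbb R)\to H^2(\pi_1(U);\mathbb R)$ is injective, because the central $\mathbb Z$ survives in $H_1(U)$. Therefore $H^2(\rho(\Phi);\mathbb R)\to H^2(\Phi;\mathbb R)$ is not injective, and $\ker\rho$ is infinite. ∎

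## 8. Open Problems and Future Directions

The size of $n_0$ comes from applying Lemma 3.1 to very large posets. Relation (W) itself involves only six generators.

**Problem 8.1.** Determine the pairs $(n,d)$ for which Theorems 1 and 2 hold. Do they hold for surfaces of large degree, or for the quintic threefold?

**Problem 8.2.** Compute the finite group $\ker\rho/\Phi_\infty$. Is it detected by the mapping class groups of $M$ and $\widehat M$?

**Question 8.3.** Is $\Phi_\infty$ normally generated by the commutator in (W), together with elements that are central modulo that commutator?

**Problem 8.4.** Find the analogue of Theorem 1 for a sufficiently ample linear system on a simply connected projective manifold of large dimension.
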